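\documentclass[12pt, reqno, a4paper]{amsart}
\usepackage{amssymb, amsmath, amsthm, enumerate, mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\left| #1\right|}
\newcommand{\norm}[1]{\| #1\|}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\qp}{\mathrm{qp}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

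\title[Pointwise convergence along $n$, $2n$, $n^2$]{A pointwise ergodic theorem along $n$, $2n$, $n^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the multiple ergodic averages along $n$, $2n$, $n^2$ converge almost everywhere in every invertible probability-preserving system.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Pointwise convergence}
The Furstenberg--Bergelson--Leibman conjecture \cite{Bergelson, BL} predicts that multiple ergodic averages along integer polynomials converge almost everywhere. For an arbitrary transformation, Bourgain proved this for one polynomial \cite{BourgainArithmetic} and for two linear polynomials \cite{BourgainDouble}. Krause, Mirek and Tao \cite{KMT} treated the pair $n$, $P(n)$, and Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW} treated any number of polynomials of distinct degrees. More is known under dynamical hypotheses: see \cite{DL} for $K$-systems, and \cite{OpenAI} for linear iterates of a mixing transformation. We settle the case of two linear polynomials and one quadratic, with no hypothesis on the system.

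\begin{theorem}[Pointwise convergence]\label{main}
Let $a_1, a_2$ be distinct nonzero integers and let $P \in \Z[n]$ have degree two. Let $T$ be an invertible measure-preserving transformation of a probability space $(\mathcal X, \nu)$, and let $f_1, f_2, h \in L^\infty(\nu)$. Then the averages
\begin{equation}\label{averages}
\frac1N \sum_{n=1}^N f_1(T^{a_1n}\mathsf x)\, f_2(T^{a_2n}\mathsf x)\, h(T^{P(n)}\mathsf x)
\end{equation}
converge for almost every $\mathsf x \in \mathcal X$.
\end{theorem}

In the four results on arbitrary transformations quoted above, the limit for an ergodic $T$ is determined by the Kronecker factor. This is false for $n$, $2n$, $n^2$, on account of the identity
\begin{equation}\label{identity}
(x+2n)^2 - 2(x+n)^2 + x^2 + 2x = 2(x+n^2).
\end{equation}
Frantzikinakis \cite{Frantzikinakis} showed that one needs the two-step affine factor instead. For the circle method of \cite{KMT, KMPWW}, the consequence of \eqref{identity} is that none of the three functions can be confined to the major arcs.

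\subsection{Fourier correlation}
Our proof requires an inverse theorem over the integers for the progression $x$, $x+a_1n$, $x+a_2n$, $x+P(n)$. Over finite fields, Kuca \cite{Kuca} showed that the last term of $x$, $x+n$, $x+2n$, $x+n^2$ is controlled by its Fourier coefficients. Over the integers, Bychawski, G{\l}owacki and Spyrydonov \cite{BGS} obtained an inverse theorem with $n^3$ in place of $n^2$, and identified \eqref{identity} as the obstacle in the quadratic case. We need a version in which $x$ is confined to a sparse collection of short intervals.

\begin{theorem}[Sparse inverse theorem]\label{inverse}
Fix $a_1, a_2, P$ as above, a number $\lambda \in (1,2]$ and a power of two $C_0$. There is a constant $C$ with the following property. Let $N$ be a power of two and $0 < \eta \leq \epsilon \leq 1/100$. Let $u : \Z \to \C$ be supported on a dyadic interval $Z$ of length $C_0N^2$, with $\E_{z \in Z}|u(z)|^2 \leq 1$. Suppose that, for a proportion at least $\eta$ of the dyadic intervals $I \subset Z$ of length $N$, there are 1-bounded $f_1, f_2$ with
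\[
\E_{x \in I}\abs{\E_{N < n \leq \lambda N}\, f_1(x+a_1n) f_2(x+a_2n) u(x+P(n))} \geq \epsilon.
\]
Then for each integer $r \geq (\log 1/\eta)^C$, either $N \leq 2^{Cr}$ or
\[
\E_{Z'} \sup_{\theta}\abs{\E_{z \in Z'} u(z)e(\theta z)} \geq \exp\bigl(-(\log 1/\epsilon)^C\bigr),
\]
where $Z'$ runs over the dyadic subintervals of $Z$ of length $2^{-r}|Z|$.
\end{theorem}

It matters that the final bound does not depend on $\eta$, and that $u$ need not be bounded.

\subsection{An outline of our argument}
We transfer the problem to $\Z$. There we show that, up to an error $\delta$, the averages at a typical point are determined by their values at $\delta^{-O(1)}$ scales, the scales depending on the point. As in Bourgain's work \cite{BourgainDouble}, the functions are approximated by short exponential sums, which a stopping time updates as the scale decreases.

Theorem \ref{inverse} lets us replace $h$ by a trigonometric polynomial. The identity \eqref{identity} then tells us which quadratic phases are relevant to $f_1$ and $f_2$. For exponential sums of this kind, the average can change only at a scale where the difference of two frequencies becomes indistinguishable from a rational of small height. There are too many such scales, since the number of frequencies is quasipolynomial in $1/\delta$. However, each such event enlarges a neighbourhood of one of the two frequencies by a constant factor, so we can charge each frequency only polylogarithmically often. An energy argument then reduces the number of scales to $\delta^{-O(1)}$.

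To prove Theorem \ref{inverse} we replace functions, one at a time, by their dual functions and then by the local structured functions with which these correlate. This is the device used by Peluse and Prendiville \cite[\S3]{PP} for the pattern $x$, $x+n$, $x+n^2$. Here the structured functions are nilsequences in the first instance. We simplify them using quantitative equidistribution, an approach to polynomial progressions found in \cite{LengPeriodic, PSS}.

In \S\ref{iteration sec} we deduce Theorem \ref{main} from an approximation lemma. Theorem \ref{inverse} is proved in \S\S\ref{parabola sec}--\ref{inverse sec}, and the approximation lemma in \S\S\ref{regularity sec}--\ref{approximation sec}.

\subsection{Notation}
\subsubsection{Standard conventions}
We write $[H] = \{1, \dots, H\}$, $[\pm H] = \{-H, \dots, H\}$, $\T = \R/\Z$ and $e(\theta) = e^{2\pi i\theta}$. The symbol $\E$ denotes an average, $\cC$ denotes complex conjugation, and $\norm{\theta}_\T$ is the distance to $\Z$. A function is \emph{1-bounded} if its modulus is at most $1$. For a finite interval $J \subset \Z$, put
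\[
\norm{F}_J := \bigl(\E_{z\in J}|F(z)|^2\bigr)^{1/2}, \qquad \norm{F}_{\mathrm{Four}(J)} := \sup_\theta\abs{\E_{z \in J}F(z)e(\theta z)},
\]
and let $U^s(J)$ be the normalised Gowers norm. We use $\ll$ and $O(\cdot)$ as usual. The letters $C$ and $c$ denote large and small positive constants, which may change from line to line.

\subsubsection{Local conventions}
Translating $h$ or $u$, we may take $P(n) = b_2n^2 + b_1n$. Put $a_0 := 0$. All constants may depend on $a_1, a_2, P, \lambda$ and $C_0$. We write $\qp(\delta)$ for a positive quantity bounded by $\exp((\log 1/\delta)^{O(1)})$. This class is closed under composition, in the sense that $\qp(1/\qp(\delta)) = \qp(\delta)$.

A \emph{dyadic interval of level $k$} is a set $[2^km, 2^k(m+1)) \cap \Z$. The \emph{size} of a family of dyadic subintervals of $Z_0$ is the sum of their lengths divided by $|Z_0|$. This is the expected number of members containing a random point of $Z_0$. A \emph{tree} is a family of dyadic intervals which has a largest member, its \emph{top}, and contains every dyadic interval lying between a member and the top.

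At \emph{scale} $j$ we put $N := 2^j$ and $\cN := (N, \lambda N] \cap \Z$, ignoring the finitely many scales at which $\cN$ is empty. Define
\[
A_j(f_1, f_2, h)(x) := \E_{n \in \cN}\, f_1(x+a_1n)f_2(x+a_2n)h(x+P(n)).
\]
Let $I_j(x) \subset Y_j(x) \subset Z_j(x)$ be the dyadic intervals containing $x$ of lengths $N$, $C_0N$ and $C_0N^2$. We call $I_j(x)$ \emph{interior} if $x' + a_1n,\ x'+a_2n \in Y_j(x)$ and $x' + P(n) \in Z_j(x)$ for all $x' \in I_j(x)$ and $n \in \cN$. In that case we also say that $j$ is interior for $x$. When proving Theorem \ref{main} we fix $C_0$ so large that, at each scale, at least $9/10$ of the intervals in each $Z_j(x)$ are interior.

\section{Iterating the approximation}\label{iteration sec}

We first show how Theorem \ref{main} follows from the next lemma, whose proof occupies the rest of the paper. In it, only scales $j \leq J$ are considered, and sizes are relative to a dyadic interval $\Omega$ of length $C_04^J$.

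\begin{lemma}[Approximation lemma]\label{approximation}
Let $\delta > 0$ be sufficiently small, let $f_1, f_2, h : \Z \to \C$ be 1-bounded, and write $A_j = A_j(f_1,f_2,h)$. There is a family $\cS$ of interior intervals, of size at most $\delta^{-70}$, such that the following hold.
\begin{enumerate}[{\normalfont (i)}]
\item Every interior interval of scale at most $1/\delta$ lies in $\cS$.
\item If $j$ is interior for $x$, then $\pi_x(j) := \min\{l \geq j : I_l(x) \in \cS\}$ exists.
\item Let $\cT$ be any family of interior intervals of size at most $\delta^{-71}$. Then for all $x \in \Omega$ outside a set of density $O(\delta)$ we have
\[
A_j(x) = A_{\pi_x(j)}(x) + O(\delta) \qquad\text{whenever } I_j(x) \in \cT.
\]
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main} given Lemma \ref{approximation}]
Let $\cS_m$ be the family associated to $\delta = 2^{-m}$. For large $m$ we may take $\cT = \cS_{m+1}$ in (iii). Once $2^m \geq J$, the family $\cS_m$ contains every interior interval. Fix a large $m_0$ and compose the maps $\pi_x$ from such an $m$ down to $m_0$. Outside a set of density $O(2^{-m_0})$, this gives a nondecreasing map from the interior scales of $x$ to $\{l : I_l(x) \in \cS_{m_0}\}$ which alters $A_j(x)$ by $O(2^{-m_0})$. By Markov's inequality, the latter set has at most $2^{71m_0}$ elements outside a further set of density $2^{-m_0}$.

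Hence for every $\epsilon > 0$ there is a $K$, independent of $J$ and of the functions, with the following property. For all but a proportion $\epsilon$ of $x \in \Omega$, there do not exist interior scales
\begin{equation}\label{jumps}
j_1 < j_1' < \dots < j_K < j_K' \leq J \quad\text{with}\quad |A_{j_i}(x) - A_{j_i'}(x)| > \epsilon \text{ for all } i.
\end{equation}

We now apply Calder\'on's transference argument \cite{Calderon}. Normalise the functions in Theorem \ref{main} to be 1-bounded, and let $\tilde A_j(\mathsf x)$ be the average of the summand in \eqref{averages} over $2^j < n \leq \lambda2^j$. Suppose that $\tilde A_j$ diverges on a set of positive measure. Then for some $\epsilon$, and with $K$ as above, there is a $J$ such that a set $\mathcal X_1$ of measure at least $2\epsilon$ has $2K$ disjoint jumps exceeding $\epsilon$ among the scales up to $J$.

Choose $\mathsf x \in \mathcal X$ and $x \in \Omega$ independently at random. Then $T^x\mathsf x$ is independent of $x$. Given $T^x \mathsf x \in \mathcal X_1$, each of its $2K$ pairs of scales is interior for $x$ with probability at least $4/5$. So at least $K$ pairs are interior with probability at least $3/5$. Thus \eqref{jumps} holds for the sequences $f_1(T^\cdot\mathsf x)$, $f_2(T^\cdot \mathsf x)$, $h(T^\cdot \mathsf x)$ with probability at least $6\epsilon/5$, a contradiction.

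Therefore $\tilde A_j$ converges almost everywhere, for each rational $\lambda \in (1,2]$. The averages \eqref{averages} converge in $L^2$ by \cite{HK, Leibman}, so the limit of $\tilde A_j$ does not depend on $\lambda$. Taking convex combinations, \eqref{averages} converges almost everywhere to this limit along each sequence $\lfloor\lambda2^j\rfloor$. The summands are bounded and the rationals are dense in $(1,2]$, so the full sequence converges.
\end{proof}

\section{Averages along a parabola}\label{parabola sec}

In this section and the next, $N$ is a large power of two. Functions are supported on an interval of length $O(N^2)$, and $\norm{u}_p := (N^{-2}\sum_z|u(z)|^p)^{1/p}$. For $i = 0,1,2$ define
\[
\M_iu(x) := \E_{N \leq n \leq 5N}\,|u(x + P(n) - a_in)|.
\]
Suppose that $x$ is uniform on an interval of length at least $N$, and that $n$ is independent of $x$ and uniform on a subinterval of $[N,5N]$ of length $\gg N$. Consecutive values of $P(n) - a_in$ differ by $\gg N$, so
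\begin{equation}\label{spread}
x + P(n) - a_in \text{ takes each value with probability } O(N^{-2}).
\end{equation}
In particular $\E_{x\in I}\M_iu(x)^p \ll \norm{u}_p^p$ for every interval $I$ of length $N$. On most intervals much more is true. The following is a local form of the $\ell^p$-improving phenomenon (compare \cite{HLY}). Its proof uses Bourgain's truncated divisor argument \cite{BourgainLambda}.

\begin{lemma}[Local improving]\label{improving}
Let $\norm{u}_2 \ll 1$. For all but $O(N^{1-c})$ dyadic intervals $I$ of length $N$, the following hold for every $p \geq 1$ and $\Lambda \geq 1$.
\begin{enumerate}[{\normalfont (i)}]
\item The set $\{\M_iu > \Lambda\}$ has density $O_p(\Lambda^{-p} + N^{-c_p})$ in $I$.
\item $\norm{\M_iu}_I^2 \ll \norm{u}_1^{1/4} + N^{-c}$.
\item On $I$ we have $\M_iu = m_1 + m_2$, where $m_1, m_2 \geq 0$, $\E_Im_1^p \ll_p 1$ and $\E_Im_2 \ll_p N^{-c_p}$.
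\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $u \geq 0$. Put $Q(n) := P(n) - a_in$ and $R := N^{1/100}$. Let $\varphi$ be the distribution of $\lfloor Q(t)\rfloor$ for $t$ uniform in the real interval $[N,5N]$. Both the supremum and the total variation of $\varphi$ are $O(N^{-2})$, so $\hat\varphi(\beta) := \sum_m\varphi(m)e(\beta m) \ll (N^2\norm{\beta}_\T)^{-1}$. Use the usual major arc approximation within $R^3/N^2$ of the fractions of denominator at most $R$, and Weyl's inequality elsewhere. This gives
\[
\E_{N \leq n \leq 5N}\,e(\theta Q(n)) = \sum_{q \leq R}\ \sum_{b \in (\Z/q\Z)^\times} G(b/q)\hat\varphi(\theta - b/q) + O(N^{-c})
\]
uniformly in $\theta$, with Gauss sums $G(b/q) \ll q^{-1/2}$.

By Parseval's identity, the error contributes a function whose norm $\norm{\cdot}_I$ is $O(N^{-c})$ for all but $O(N^{1-c})$ intervals $I$. Fix one of the remaining intervals and a point $x_0$ in it. The main term is
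\[
\sum_{b/q}G(b/q)e(bx/q)\gamma_{b/q}(x), \qquad \gamma_{b/q}(x) := \sum_z\varphi(z-x)u(z)e(-bz/q).
\]
For $x \in I$ we have $\sum_z|\varphi(z-x) - \varphi(z-x_0)|^2 \ll N^{-3}$, so $\gamma_{b/q}(x) = \gamma_{b/q}(x_0) + O(N^{-1/2})$. By the large sieve, $\sum_{b/q}|\gamma_{b/q}(x_0)|^2 \ll 1$.

Let $E \subset I$ have density $\eta$, and let $\phi$ be supported on $E$ with $\norm{\phi}_I = 1$. By the Cauchy--Schwarz inequality,
\[
|\E_I\phi\,\M_iu|^2 \ll N^{-c} + \sum_{q \leq R}q^{-1}\sum_{b \in (\Z/q\Z)^\times}|\E_{x \in I}\phi(x)e(bx/q)|^2.
\]
Fix an integer $k \geq 4$ and put $R_1 := \min(1/\eta, R^{1/k})$. The moduli $q > R_1$ contribute $O(1/R_1)$, again by the large sieve. Write $d(t)$ for the number of divisors of $t$ not exceeding $R_1$. On completing the sum over $b$, the moduli $q \leq R_1$ contribute at most
\[
\E_{x,x' \in I}|\phi(x)\phi(x')|\,d(x-x') \leq \eta^{1-2/k}\bigl(\E_{x,x' \in I}\,d(x-x')^k\bigr)^{1/k} \ll_k \eta^{1-2/k}(\log 2R_1)^{O_k(1)}.
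\]
By duality we conclude that
\begin{equation}\label{restricted}
\norm{1_E\M_iu}_I^2 \ll_k \eta^{1-3/k} + N^{-c/k}.
\end{equation}

Part (i) follows on taking $E = \{\M_iu > \Lambda\}$ and $k$ large. For (ii), take $k = 6$ and $E = \{\M_iu > \norm{u}_1^{1/2}\}$, which has density $O(\norm{u}_1^{1/2})$. For (iii), cut $\M_iu$ at a sufficiently small power of $N$. Apply (i) below this height and the bound $\norm{\M_iu}_I \ll 1$ above it.
\end{proof}

\section{The sparse inverse theorem}\label{inverse sec}

\subsection{Three results from higher order Fourier analysis}
For finite sets $E_i \subset \Z$, define the box norm by
\[
\norm{w}_{E_1, \dots, E_s}^{2^s} := \sum_z\E_{m^0, m^1 \in E_1 \times\dots\times E_s}\prod_{\omega \in \{0,1\}^s}\cC^{|\omega|}w(z + m_1^{\omega_1} + \dots + m_s^{\omega_s}).
\]
When $s \geq 2$, enlarging the $E_i$ by a factor $K$ reduces this by at most $K^{O_s(1)}$. This and the other elementary properties of box norms are in \cite[Lemma 3.5]{KKL}. Combined with them, \cite[Theorem 1.10]{KKL} has the following special case. Throughout, $\kappa > 0$ is sufficiently small.

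\begin{theorem}[Kravitz--Kuca--Leng]\label{KKL}
Fix nonzero linear forms $l_1, \dots, l_7 : \Z^3 \to \Z$. There is an integer $s \geq 2$ such that, if $\kappa^{-C} \leq H \leq N$, $w$ is 1-bounded and
\[
\E_{k \in [\pm H]^3}\norm{w}_{l_1(k)\cdot[\pm H], \dots, l_7(k)\cdot[\pm H]}^{2^7} \geq \kappa N^2,
\]
then $\norm{w}_{[\pm H^2], \dots, [\pm H^2]}^{2^s} \geq \kappa^{O(1)}N^2$.
\end{theorem}

We follow the terminology for nilmanifolds in \cite{Leng}. A \emph{$\kappa$-nilsequence} is a sequence $F(g(n)\Gamma)$, with $g$ polynomial, for which $G/\Gamma$ has degree $O(1)$, dimension $(\log 1/\kappa)^{O(1)}$ and complexity $\qp(\kappa)$, and $F$ has Lipschitz norm $\qp(\kappa)$. Suppose that $G$ has step $m$, and write $G_{(m)}$ for the last nontrivial term of its lower central series. We call the nilsequence \emph{vertical}, with frequency $\xi$, if $\xi$ has size $\qp(\kappa)$ and $F(g_0\,\cdot) = e(\xi(g_0))F$ for all $g_0 \in G_{(m)}$. Up to any prescribed uniform error $1/\qp(\kappa)$, a $\kappa$-nilsequence is a sum of $\qp(\kappa)$ vertical ones \cite[Appendix A]{Leng}.

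\begin{theorem}[Leng--Sah--Sawhney \cite{LSS}]\label{LSS}
If $w$ is 1-bounded and $\norm{w}_{U^s(J)} \geq \kappa$, then $|\E_Jw\chi| \geq 1/\qp(\kappa)$ for some 1-bounded $\kappa$-nilsequence $\chi$.
\end{theorem}

The next statement consists of the main theorem and Lemma A.1 of \cite{Leng}.

\begin{theorem}[Leng]\label{Leng}
Let $F(g(n)\Gamma)$ be a $\kappa$-nilsequence in $d = O(1)$ variables, on a group $G$ of step $m$.
\begin{enumerate}[{\normalfont (i)}]
\item Suppose that it is vertical with frequency $\xi \neq 0$, and that its mean on $[H]^d$ has modulus at least $\kappa$. Then either $H \leq \qp(\kappa)$, or there are at most $\dim G$ horizontal characters $\zeta$ of size $\qp(\kappa)$, with $\norm{\zeta\circ g}_{C^\infty[H]^d} \leq \qp(\kappa)$, such that $\xi([w_1, \dots, w_m]) = 0$ for all $w_1, \dots, w_m$ in their joint kernel.
\item Given linearly independent horizontal characters obeying these bounds, we may factorise $g = \sigma g'\gamma$, where $\sigma$ is $(\qp(\kappa), H)$-smooth, $\gamma$ is $\qp(\kappa)$-rational, and $g'$ takes values in their joint kernel.
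\end{enumerate}
\end{theorem}

We need Theorem \ref{LSS} for unbounded functions.

\begin{lemma}[Unbounded functions]\label{unbounded}
In Theorem \ref{LSS}, 1-boundedness of $w$ may be replaced by the condition $\E_J|w|^{2^s} \leq 1$.
\end{lemma}

\begin{proof}
Embed $J$ in a cyclic group of order $2^{s+1}|J|$ and write the norm as a Gowers inner product. Given one vertex of a random cube, each other vertex is uniformly distributed. So, by H\"older's inequality, the dual function at any vertex is bounded. Restrict it to $J$ and insert its conjugate at that vertex. The inner product remains large, so by the Gowers--Cauchy--Schwarz inequality the restricted dual function has large $U^s$-norm. By Theorem \ref{LSS} it correlates with a $\kappa$-nilsequence $\chi$. In other words, we may put $1_J\chi$ at that vertex and keep an inner product of size $1/\qp(\kappa)$.

Do this successively at every vertex but one, and then fix the sides of the cube. We find that $w$ correlates, on a subinterval of $J$, with a product of $\kappa$-nilsequences. To finish, approximate the indicator of the subinterval in $L^2$ by a trigonometric polynomial.
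\end{proof}

\subsection{Cubes}
For $t = (t_0,t_1,t_2)$ put $x' = x - a_1t_1 - a_2t_2$ and $n' = n + t_0+t_1+t_2$, and define
\[
z(x,n,t) := x' + P(n'), \qquad y_i(x,n,t) := x' + a_in' \quad (i = 0,1,2).
\]
Then $y_i$ does not depend on $t_i$, and $z = y_i + P(n') - a_in'$. Hence for $H \leq N$, $n \in \cN$ and $t \in [H]^3$ we have
\begin{equation}\label{one variable}
\E_{t_i \in [H]}|u(z(x,n,t))| \ll (N/H)\,\M_iu(y_i(x,n,t)).
\end{equation}
Given $t^0, t^1 \in \Z^3$ and $\omega = (\omega_0,\omega_1,\omega_2) \in \{0,1\}^3$, write $t^\omega := (t_0^{\omega_0}, t_1^{\omega_1}, t_2^{\omega_2})$ and $z_\omega := z(x,n,t^\omega)$. Set
\[
\Box_H(w;x,n) := \E_{t^0,t^1 \in [H]^3}\prod_\omega\cC^{|\omega|}w(z_\omega) \geq 0.
\]

\begin{lemma}[Gowers norm control]\label{gowers}
There is a constant $s$ such that the following holds. Let $X$ be an interval of length $O(N^2)$, let $\cN' \subset [N,5N]$ be a translate of $\cN$, and let $\kappa^{-C} \leq H \leq \kappa^C|X|/N$. Suppose that $w$ is 1-bounded and $\E_{x \in X, n \in \cN'}\Box_H(w;x,n) \geq \kappa$. Then $\Z$ may be partitioned into intervals $J$ of some length $\ell \in [H^2, N^2]$ so that
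\[
\sum_J\norm{w}_{U^s(J)} \geq \kappa^{O(1)}N^2/\ell.
\]
\end{lemma}

\begin{proof}
Put $k = t^1 - t^0$, and let $z$ and $n'$ correspond to $t^0$. Then
\[
z_\omega = z + l_\omega(k)n' + \gamma_\omega(k), \qquad l_\omega(k) := 2b_2\,\omega\cdot k,
\]
where $\gamma_\omega$ depends only on $k$, and $\gamma_0 = 0$. For each $\omega \neq 0$ take $m_\omega \in [\pm H]$, and shift $(z,n')$ by $(-\sum_\omega l_\omega(k)m_\omega, \sum_\omega m_\omega)$. This moves $x$ by $O(NH)$ and $n$ by $O(H)$, so it changes the average by at most $\kappa/2$.

After the shift, the factor at $\omega \neq 0$ does not depend on $m_\omega$. Seven applications of the Cauchy--Schwarz inequality, followed by \eqref{spread}, give the hypothesis of Theorem \ref{KKL} with $\kappa^{O(1)}$ in place of $\kappa$. In its conclusion, cut $\Z$ at random into intervals of length $\kappa^{-O(1)}H^2$, long enough that few cubes meet two of them. Enlarging the boxes on each interval completes the proof.
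\end{proof}

The next lemma shows that linear phases are essentially the only nilsequences for which $\Box_H$ is large.

\begin{lemma}[Lowering the step]\label{step}
Let $\chi$ be a vertical $\kappa$-nilsequence on a group of step $m \geq 1$. Suppose that $\Box_H(\chi;x,n) \geq \kappa$, where $n = O(N)$ and $H \leq N$. Then either $H \leq \qp(\kappa)$, or there is an
\[
\ell \geq N^2(H/N)^{O(1)}/\qp(\kappa)
\]
with the following property. On each interval $J$ of length at most $\ell$ lying within $O(N^2)$ of $x$, and up to a prescribed error $1/\qp(\kappa)$ in $\norm{\cdot}_J$, the function $\chi$ is a sum of $\qp(\kappa)$ many $\kappa$-nilsequences of step at most $m-1$. When $m = 1$, the summands are instead linear phases with coefficients of size $\qp(\kappa)$.
\end{lemma}

\begin{proof}
Write $\chi = F(g(\cdot)\Gamma)$, with frequency $\xi$. If $\xi = 0$ we simply pass to $G/G_{(m)}$, so assume otherwise. Let $z_* := x + P(n)$, and write $M$ for any quantity of the form $\qp(\kappa)(N/H)^{O(1)}$.

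We begin with an observation about real polynomials $p_\omega(z) = \sum_r\theta_{\omega,r}(z-z_*)^r$ of bounded degree. Suppose that $\sum_\omega p_\omega(z_\omega)$, as a polynomial in $(t^0,t^1)$, has $C^\infty[H]^6$-norm at most $\qp(\kappa)$. Write $\omega^S := \prod_{i\in S}\omega_i$. We claim that, for some positive integer $q \leq \qp(\kappa)$,
\begin{equation}\label{coefficients}
\norm{q\theta_{\omega,r}}_\T \leq MN^{-2r}\quad(r \geq 2), \qquad \Bigl\|q\sum_\omega\omega^S\theta_{\omega,1}\Bigr\|_\T \leq MN^{-2}\quad(|S| \leq 2).
\end{equation}

To see this, substitute $t^0 = (v,0,0)$ and $t^1 = t^0 + k$. After multiplication by a constant, each coefficient of total degree $d \geq 1$ lies within $MN^{-d}$ of an integer. Now $z_\omega - z_*$ equals $b_2(v + \omega\cdot k)^2$ plus a linear form with integer coefficients of size $O(N)$. So the coefficients of degree $d$ in $(z_\omega - z_*)^r$ are integers of size $O(N^{2r-d})$.

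We argue by downward induction on $r$. The coefficient of $v^{2r-|S|}\prod_{i \in S}k_i$ is a fixed nonzero multiple of $\sum_\omega\omega^S\theta_{\omega,r}$, plus terms involving larger $r$, which are already under control. When $r \geq 2$, every $S \subset \{0,1,2\}$ is available and inclusion--exclusion isolates each $\theta_{\omega,r}$. When $r = 1$, the sets with $|S| \leq 2$ are available. This proves \eqref{coefficients}.

If $m = 1$, then $\chi$ is a multiple of a polynomial phase $e(p)$. By Weyl's inequality in several variables \cite[Proposition 4.3]{GT}, the observation applies with $p_\omega = (-1)^{|\omega|}q'p$ for some $q' \leq \qp(\kappa)$. Thus $J$ splits into $\qp(\kappa)$ progressions, on each of which $\chi$ is uniformly close to a multiple of a linear phase.

Now let $m \geq 2$. The product $\prod_\omega\cC^{|\omega|}\chi(z_\omega)$ is a vertical $\kappa$-nilsequence in six variables on $G^8$, of at most twice the degree, with frequency $((-1)^{|\omega|}\xi)_\omega$. Theorem \ref{Leng}(i) supplies horizontal characters $\zeta = (\zeta_\omega)_\omega$. For each of these and each $|S| \leq 2$, put $\zeta^S := \sum_\omega\omega^S\zeta_\omega$. Applying \eqref{coefficients} to $p_\omega = \zeta_\omega\circ g$ shows that $\norm{q\zeta^S\circ g}_{C^\infty(J)} \leq 1$, provided that $\ell$ is chosen suitably.

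Let $G'$ be the joint kernel of all the $\zeta^S$, a normal subgroup of $G$. If $w \in G'$ and $|S| \leq 2$, then $(w^{\omega^S})_\omega$ lies in the kernel of every $\zeta$. Given $w_1, \dots, w_m \in G'$, form the commutator of
\[
(w_1^{\omega_0})_\omega,\quad (w_2^{\omega_1\omega_2})_\omega,\quad (w_3)_\omega,\ \dots,\ (w_m)_\omega.
\]
It equals $[w_1, \dots, w_m]$ at $\omega = (1,1,1)$ and is trivial at every other vertex. Hence $\xi$ vanishes on $G'_{(m)}$.

Apply Theorem \ref{Leng}(ii) on $J$ to a maximal independent subset of the $q\zeta^S$. Split $J$ into $\qp(\kappa)$ progressions, on each of which $\sigma$ is nearly equal to a constant $\sigma_0$ and $\gamma\Gamma$ equals a constant $\gamma_0\Gamma$. On such a progression, $\chi$ is uniformly close to $F(\sigma_0\gamma_0\cdot\gamma_0^{-1}g'\gamma_0\Gamma)$. This descends to $G'/G'_{(m)}$, and it is a $\kappa$-nilsequence by the estimates on Mal'cev bases in \cite[Appendix B]{Leng}.

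In both cases we finish by approximating the indicators of the progressions by trigonometric polynomials in $\norm{\cdot}_J$.
\end{proof}

\subsection{Replacing functions by local phases}
The following is a variant of the local functions of \cite{PP}.

\begin{definition}[Local phase]
A \emph{local phase of resolution $\ell$} is a 1-bounded function which is a multiple of a linear phase on each member of some partition of $\Z$ into intervals of length $\ell$.
\end{definition}

Given eight functions $u_\omega$, a length $H \leq N$, an interval $X$ and a 1-bounded weight $\psi$, put
\begin{equation}\label{B def}
B(x) := \E_{n \in \cN}\,\E_{t^0,t^1 \in [H]^3}\prod_\omega u_\omega(z_\omega), \qquad \cB := \E_{x \in X}\psi(x)B(x).
\end{equation}
When $|X| \ll N^2$, this involves only the values of the $u_\omega$ on an interval of length $O(N^2)$.

\begin{lemma}[Replacement lemma]\label{replacement}
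Let $\delta$ be small, $L \geq 1$, $\delta N \leq H \leq N$ and $N^2/L \leq |X| \ll N^2$. Suppose that $\norm{u_0}_2 \ll 1$, that the other $u_\omega$ are 1-bounded, and that $|\cB| \geq \delta$. Fix $\omega \neq 0$. Then either $N \leq L^{O(1)}\qp(\delta)$, or $u_\omega$ may be replaced by a local phase of resolution at least $N^2/(L^{O(1)}\qp(\delta))$ in such a way that $|\cB| \geq 1/\qp(\delta)$.
\end{lemma}

\begin{proof}
Write $\cB(w)$ for the form with $w$ in place of $u_\omega$. Suppose that $w$ is 1-bounded, $\kappa \leq \delta$ and $1 \leq H' \leq \kappa^CN$. We claim that
\begin{equation}\label{box control}
|\cB(w)| \geq \kappa \quad\Longrightarrow\quad \E_{(x,n)}\Box_{H'}(w;x,n) \geq \kappa^{O(1)},
\end{equation}
where the average is over some translate of $X \times\cN$ on which $N \leq n \leq 5N$. Indeed, by \eqref{spread} we may truncate $u_0$ at height $O(1/\kappa)$. We may then add a random element of $[H']^3$ to $t^\omega$. Every other vertex is independent of one of its three coordinates, so three applications of the Cauchy--Schwarz inequality give \eqref{box control}.

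\emph{The dual function.} Write $\cB(w) = N^{-2}\sum_zw(z)D(z)$, and pick $i$ with $\omega_i = 1$. Then $z_\omega$ does not involve $t_i^0$, so \eqref{one variable} gives
\[
|D(z)| \ll \delta^{-1}N^2\,\E\bigl[\M_iu_0(y_i(x,n,t^0))\,1_{z_\omega = z}\bigr].
\]
Apply Lemma \ref{improving}(iii). On the exceptional intervals, which form a proportion $O(LN^{-c})$ of those near $X$, put all of $\M_iu_0$ into $m_2$. Jensen's inequality and \eqref{spread} then give, for any fixed $p$,
\[
D = D_1 + D_2, \qquad \norm{D_1}_p \ll_p \delta^{-1}, \qquad \norm{D_2}_1 \ll_p \delta^{-1}LN^{-c_p}.
\]
Since $N$ is large, $D_2$ is negligible in what follows.

Let $D^\flat := D_11_{|D_1| \leq \delta^{-2}}$. With $s$ as in Lemma \ref{gowers}, we have
\begin{equation}\label{tail}
\norm{D_1 - D^\flat}_{2^s}^{2^s} \ll_p \delta^{p - 2^{s+1}}.
\end{equation}
Hence $\norm{D^\flat}_1 \gg \delta$, and so $|\cB(\delta^2\overline{D^\flat})| \gg \delta^4$. By \eqref{box control} and Lemma \ref{gowers}, there is a partition into intervals $J$ of length at least $\delta^{O(1)}N^2/L^2$ on which $\norm{D^\flat}_{U^s(J)}$ has average at least $\delta^{O(1)}$. This exponent does not depend on $p$. Taking $p$ large in \eqref{tail}, the same holds for $D_1$.

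On a proportion $\delta^{O(1)}$ of the intervals $J$ we therefore have both $\norm{D_1}_{U^s(J)} \geq \delta^{O(1)}$ and $\E_J|D_1|^{2^s} \leq \delta^{-O(1)}$. Lemma \ref{unbounded} now produces a 1-bounded $w$, equal to a $\delta$-nilsequence on each $J$, with $|\cB(w)| \geq 1/\qp(\delta)$.

\emph{Lowering the step.} Suppose that we have such a $w$, with intervals of length $\ell \geq N^2/(L^{O(1)}\qp(\delta))$ and groups of step at most $m$. Expand each piece into vertical nilsequences and apply the pigeon-hole principle. We may then assume that every piece is vertical and that $|\cB(w)| \geq 2\kappa$, where $\kappa = 1/\qp(\delta)$.

Put $H' := \lfloor\kappa^C\ell/N\rfloor$. Let $w'$ be the restriction of $w$ to those $J$ in which every cube average $\Box_{H'}(w;x,n)$, with $N \leq n \leq 5N$ and all vertices in $J$, is less than $\kappa^C$. By \eqref{spread}, the cubes based at $(x,n)$ meet two intervals with probability $O(NH'/\ell)$. So \eqref{box control} shows that $|\cB(w')| < \kappa$ when $C$ is large.

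Lemma \ref{step} applies on each of the remaining intervals. Its errors are harmless, because $|\cB(w)| \ll \norm{w}_2$ by \eqref{spread}. Another application of the pigeon-hole principle reduces the step to $m-1$, on intervals of length at least $N^2/(L^{O(1)}\qp(\delta))$. Here we discard the few new intervals which meet two old ones. After $O(1)$ iterations we arrive at a local phase.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inverse}]
We may assume that $\epsilon$ is small and that $N > 2^{Cr}$. Put $H := \lfloor\epsilon^3N\rfloor$.

\emph{Passing to cubes.} Let $I$ be one of the given intervals. Remove the absolute value using a 1-bounded function $f_0(x)$, and shift $(x,n)$ to $(x',n')$. By \eqref{spread} and the Cauchy--Schwarz inequality the shift costs $O(\epsilon^{3/2})$, so
\[
\abs{\E_{x \in I, n\in\cN, t \in [H]^3}\,u(z)f_0(y_0)f_1(y_1)f_2(y_2)} \geq \epsilon/2.
\]

We remove $f_0, f_1, f_2$ in turn, keeping only one unbounded factor. Suppose that $|\E\,u(z)W\phi| \geq \kappa = \epsilon^{O(1)}$, where $W$ and $\phi$ are 1-bounded and $\phi$ is independent of $t_i$. Then $\E_{t_i}u(z)W$ has $L^2$-norm at least $\kappa$. Write $u = u^\flat + u^\sharp$ with $u^\flat := u1_{|u| \leq \Lambda}$, so that $\norm{u^\sharp}_1 \ll 1/\Lambda$. By \eqref{one variable} and Lemma \ref{improving}(ii), there is a $\Lambda = \epsilon^{-O(1)}$ for which $\E_{t_i}|u^\sharp(z)|$ has $L^2$-norm at most $\kappa/2$, unless $I$ is one of $O(N^{1-c})$ intervals. It follows that
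\[
\abs{\E\,\bigl(\E_{t_i}u(z)W\bigr)\overline{\bigl(\E_{t_i}\Lambda^{-1}u^\flat(z)W\bigr)}} \geq \kappa^2/(2\Lambda).
\]
After three such steps we obtain $u_0 = u$ and seven 1-bounded functions $u_\omega$, independent of $I$, for which the function \eqref{B def} satisfies
\begin{equation}\label{sparse cubes}
|\E_IB| \geq \epsilon_1 = \epsilon^{O(1)} \quad\text{for a proportion at least $\eta/2$ of the $I \subset Z$}.
\end{equation}

\emph{Passing to a long interval.} We claim that, for a suitable power of two $L = \qp(\eta)$, some dyadic $X \subset Z$ of length $N^2/L$ has $|\E_XB| \geq \epsilon_1/2$. Suppose not. For $x \in I \subset X$, define $\psi(x)$ to be the conjugate of $\E_IB - \E_XB$. Then $\psi \ll 1$ by \eqref{spread}, and \eqref{sparse cubes} gives
\[
\E_Z\psi B = \norm{\psi}_Z^2 \gg \eta\epsilon_1^2.
\]

Truncate $u_0$ at height $\eta^{-O(1)}$ and normalise. All eight functions are now bounded and the vertices play symmetric roles, so Lemma \ref{replacement} applies at each vertex in turn, with $Z$ as the interval. The resulting local phases have $\qp(\eta)$ pieces. Select one piece of each and approximate its cutoff by a trigonometric polynomial. We may then take $u_\omega(z) = e(\theta_\omega z)$, and the form has size at least $1/M$, where $M = \qp(\eta)$ does not depend on $L$.

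Put $\theta := \sum_\omega\theta_\omega$. The form now factors as $\E_{x\in Z}\psi(x)e(\theta x)$ times an average of Weyl sums in $n$ with leading coefficient $b_2\theta$. Hence $\theta = b/q + \beta$ with $q \leq M^{O(1)}$ and $|\beta| \leq M^{O(1)}/N^2$. If $b/q \notin\Z$, the first factor is $O(q/N)$, because $\psi$ is constant on each $I$. If $b/q \in \Z$, it is $O(M^{O(1)}/L)$, because $\psi$ has mean zero on each $X$. Both are impossible when $L$ is a large power of $M$. This proves the claim.

\emph{Conclusion.} On this interval $X$, apply Lemma \ref{replacement} with $\psi = 1$ at each $\omega \neq 0$. We obtain $|\E_XB| \geq 1/\qp(\epsilon)$, where $u_0 = u$ and the other $u_\omega$ are local phases of resolution at least $N^2/\qp(\eta)$.

Fix $n, t^0, t^1$, and regard $1_X(x)\prod_{\omega \neq 0}u_\omega(z_\omega)$ as a function of $z_0$. It is a 1-bounded multiple of a linear phase on all but $\qp(\eta)$ of the intervals $Z'$. The point $z_0$ lies in one of these exceptions with probability at most $\qp(\eta)2^{-r}$. Averaging, and using \eqref{spread} and the Cauchy--Schwarz inequality, we find that
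\[
1/\qp(\epsilon) \ll \E_{Z'}\norm{u}_{\mathrm{Four}(Z')} + \qp(\eta)2^{-r/2}.
\]
The last term is negligible, by our assumption on $r$.
\end{proof}

\section{Two regularity lemmas}\label{regularity sec}

Our first lemma approximates a function on all dyadic intervals at once. It combines $\ell^1$-penalised least squares \cite{Tibshirani} with Maurey's sampling argument \cite{Pisier}.

A \emph{dictionary} is a family of 1-bounded functions $\Z \to \C^d$, parametrised continuously by a compact set. A \emph{combination} is a finite formal sum $\sum_i\beta_i\phi_i$ of its members, and the \emph{weight} of this combination is $\sum_i|\beta_i|$. If $Z$ belongs to a family $\cP$ of dyadic intervals, then $\hat Z$ denotes the smallest member of $\cP$ properly containing $Z$.

\begin{lemma}[Weak regularity]\label{weak}
Fix a dictionary, a dyadic interval $Z_0$, a function $F : \Z \to \C^d$ with $|F| \leq 2$, and $\rho, \mu \in (0,1/2)$. For each dyadic $Z \subset Z_0$ there are a combination $v_Z$ of weight $O(1/\rho)$ and a number $m(Z) \in [0,4]$ such that:
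\begin{enumerate}[{\normalfont (i)}]
\item $\norm{F - v_Z}_Z \leq \norm{F}_Z$, and $|\E_Z\langle F - v_Z, \phi\rangle| \leq \rho$ for every $\phi$ in the dictionary;
\item for disjoint dyadic intervals $Z' \subset Z$,
\[
\sum_{Z'}|Z'|\,\norm{v_Z - v_{Z'}}_{Z'}^2 \leq |Z|m(Z) - \sum_{Z'}|Z'|m(Z').
\]
\end{enumerate}
Moreover there are a family $\cP \ni Z_0$ and, for each $Z \in \cP$, a combination $v^Z$ of weight $O(1/\rho)$ with $O(\rho^{-2}\mu^{-1})$ terms, such that:
\begin{enumerate}[{\normalfont (i)}]\setcounter{enumi}{2}
\item if $Z$ is the smallest member of $\cP$ containing $Z'$, then $\norm{v^Z - v_{Z'}}_{Z'}^2 \leq \mu$;
\item we have
\begin{equation}\label{input}
\operatorname{size}(\cP) \ll 1/\mu, \qquad \norm{v^Z}_Z \ll 1, \qquad \sum_{Z \in \cP\setminus\{Z_0\}}|Z|\,\norm{v^Z - v^{\hat Z}}_Z^2 \ll |Z_0|.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v_Z$ minimise $\Phi_Z(v) := \norm{F - v}_Z^2 + \rho\operatorname{weight}(v)$, and let $m(Z)$ be the minimum. This exists by Carath\'eodory's theorem and compactness. Comparing $v_Z$ with $0$, and with $v_Z + \beta\phi$ for small $\beta$, gives the bound on the weight and (i). Convexity gives $\Phi_{Z'}(v) \geq m(Z') + \norm{v - v_{Z'}}_{Z'}^2$. Taking $v = v_Z$ and summing proves (ii).

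Sample $O(\rho^{-2}\mu^{-1})$ terms of $v_Z$ independently, with probabilities proportional to the moduli of their coefficients. This yields a combination $v^Z$ of no greater weight with $\norm{v^Z - v_Z}_Z^2 \leq \mu/8$. Generate $\cP$ from $Z_0$ by taking as the children of $Z$ the maximal dyadic $Z' \subset Z$ with $\norm{v^Z - v_{Z'}}_{Z'}^2 > \mu$. Then (iii) holds. By (ii), the children of $Z$ satisfy
\[
\mu\sum_{Z'}|Z'| \leq \sum_{Z'}|Z'|\,\norm{v^Z - v_{Z'}}_{Z'}^2 \leq \tfrac14\mu|Z| + 2\Bigl(|Z|m(Z) - \sum_{Z'}|Z'|m(Z')\Bigr).
\]
On summing over $Z \in \cP$ the last term telescopes, and (iv) follows.
\end{proof}

The second lemma deletes a few frequencies so that the rational relations among the survivors do not change with the scale.

\begin{definition}[Labelled polynomial]
Fix nonzero integers $\kappa_1, \dots, \kappa_d$ of size $O(1)$, with $d$ arbitrary. A \emph{labelled polynomial of complexity $K$} is a sum of at most $K$ terms $\beta e(\theta z)\mathbf e_i$ with $\sum|\beta| \leq K$, where $\mathbf e_1, \dots, \mathbf e_d$ is the standard basis of $\C^d$. The \emph{label} of such a term is $\kappa_i\theta \in \T$.
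\end{definition}

\begin{lemma}[Stable regularity]\label{stable}
Let $\mu$ be small, $K \geq 2$ and $L \geq (K/\mu)^{10}$. Consider only dyadic subintervals of $Z_0$ of length at least $N_0$, where $N_0 \geq L^{C\log L}$. Suppose that $\cP \ni Z_0$ is a family of these, carrying labelled polynomials $v^Z$ of complexity $K$ which satisfy \eqref{input}. Then the intervals may be partitioned into trees whose tops include $\cP$ and have size
\[
O\bigl(\mu^{-3/2}(\log L)^3\bigr),
\]
in such a way that the following holds. Consider a tree with more than one member. Let $Z^*$ be its top, and let $v$ be the polynomial carried by the smallest member of $\cP$ containing $Z^*$. Then there is a subsum $v^*$ of $v$ such that, for every $Z$ in the tree:
\begin{enumerate}[{\normalfont (i)}]
\item $\norm{v - v^*}_Z^2 \leq 100\mu$;
\item if the difference of two labels of $v^*$ lies within $L/|Z|$ of a rational with denominator at most $L$, then it lies within $1/(L|Z^*|)$ of that rational.
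\end{enumerate}
\end{lemma}

\begin{proof}
\emph{A potential on labels.} Put $g := \lceil\mu^{-1/2}\rceil$ and $K' := gK$. Call a member of $\cP$ a \emph{reset} if its generation is divisible by $g$, where $Z_0$ has generation $0$. The sizes of successive generations do not increase, so the resets have size $O(\mu^{-1/2})$. For $Z \in \cP$, let $\Theta$ be the set of labels occurring at $Z$ and at its ancestors, back to the most recent reset. Then $|\Theta| \leq K'$. Every other interval inherits $v$ and $\Theta$ from the smallest member of $\cP$ containing it.

At level $k$, join two elements of $\Theta$ if their difference lies within $3K'L2^{-k}$ of a rational with denominator at most $L$. Let $B_k(\theta,r)$ denote a ball in this graph. The \emph{$k$-clusters} are the connected components of the finer relation $\norm{\theta - \theta'}_\T \leq L2^{-k}$. With $R := 2\lceil\log_2K'\rceil + 2$, define
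\[
W_k(\theta) := \Bigl\lfloor\sum_{r=0}^R\log_2\frac{K'}{|B_k(\theta,r)|}\Bigr\rfloor,
\]
and let $V_k(\theta)$ be the minimum of $W_k$ on the $k$-cluster of $\theta$. These are integers in $[0,M]$, where $M \ll (\log L)^2$. Neither increases when $k$ decreases or when $\Theta$ is enlarged. The following property is the key to the proof.

\begin{quote}
$(*)$ Let $k \leq l$, and suppose that $V_k = V_l$ at both $\theta$ and $\theta'$. If $\theta - \theta'$ lies within $L2^{-k}$ of a rational with denominator at most $L$, then it lies within $L^22^{-l}$ of that rational.
\end{quote}

To prove $(*)$, let $\alpha$ and $\alpha'$ minimise $W_l$ on the $l$-clusters of $\theta$ and $\theta'$. Then $W_k = W_l$ at $\alpha$ and at $\alpha'$, and these two labels are equal or adjacent at level $k$. Suppose that their distance in the level $l$ graph exceeds $2R$. For each $r < R$, the balls $B_l(\alpha,r)$ and $B_l(\alpha',r)$ are then disjoint, and both lie in $B_k(\alpha,r+1) \cap B_k(\alpha',r+1)$. So one of the two labels, say $\alpha$, satisfies $|B_k(\alpha,r+1)| \geq 2|B_l(\alpha,r)|$ for at least $R/2$ values of $r < R$. This gives
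\[
\sum_{r=0}^R\bigl(\log_2|B_k(\alpha,r)| - \log_2|B_l(\alpha,r)|\bigr) \geq R/2 - \log_2K' \geq 1,
\]
contradicting $W_k(\alpha) = W_l(\alpha)$. Hence $\theta - \theta'$ lies within $L^22^{-l}$ of a rational with denominator at most $L^{2R}$. Since $2^k \geq N_0$, the two rationals coincide.

\emph{An energy.} Write $v[\,\cdot\,]$ for the subsum of terms whose labels satisfy the bracketed condition. Subsums whose labels lie in different $k$-clusters have inner product $O(K^2/L)$ on any interval of length at least $2^k$. We refer to this as \emph{orthogonality}. For $Z$ of level $k$, put
\[
\cE(Z) := \sum_{0 \leq t \leq M}\norm{v[V_k > t]}_Z^2.
\]

Take $Z^0$ of level $l$. Using its $v$ and $\Theta$, set $r_k := v[V_k < V_l]$, and for $Z \subset Z^0$ let $\cE^-(Z)$ denote the energy computed with these same data. If $Z$ has level $k$, orthogonality gives
\[
\norm{v[V_l > t]}_Z^2 \geq \norm{v[V_k > t]}_Z^2 + \norm{v[V_l > t = V_k]}_Z^2 - O(K^2/L).
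\]
Sum over $t$, and average over any dyadic partition of $Z^0$ with weights proportional to length. Writing $k(Z)$ for the level of $Z$, we obtain
\begin{equation}\label{energy drop}
\cE(Z^0) - \E_Z\,\cE^-(Z) \geq \E_Z\norm{r_{k(Z)}}_Z^2 - O(MK^2/L).
\end{equation}

The data change at the members of $\cP$. At a reset the new energy is $O(M)$. At any other member, enlarging $\Theta$ cannot increase the energy, apart from the error in orthogonality. Changing the polynomial then increases it by $O(M\norm{v^Z - v^{\hat Z}}_Z + MKL^{-1/2})$. By \eqref{input} and the Cauchy--Schwarz inequality, the sum of all these increases, weighted by $|Z|/|Z_0|$, is
\begin{equation}\label{energy input}
O(M\mu^{-1/2}).
\end{equation}

\emph{The trees.} We generate a family of \emph{checkpoints}, beginning with $Z_0$. From a checkpoint $Z^0$ of level $l$, descend $\lceil3\log_2L\rceil$ levels, making each interval that we leave into a tree with one member. If we meet a new member of $\cP$ on the way, that member becomes the next checkpoint on its branch. Otherwise we arrive at an interval $Z^*$ with $L^22^{-l} \leq 1/(L|Z^*|)$.

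Let $k_*$ be the largest level, not exceeding that of $Z^*$, for which $\norm{r_{k_*}}_{Z^*}^2 > \mu$. If there is none, let $k_*$ be one less than the lowest level considered. If $k_*$ is the level of $Z^*$, make $Z^*$ a checkpoint. Otherwise put $v^* := v - r_{k_*+1}$, and take as the next checkpoints the maximal $Z \subset Z^*$ for which
\[
k(Z) = k_*, \quad\text{or}\quad Z \in \cP, \quad\text{or}\quad \norm{r_{k_*+1}}_Z^2 > 100\mu.
\]
The intervals in $Z^*$ not contained in any of these form a tree. Property (i) is immediate, and (ii) follows from $(*)$. Checkpoints of the third kind cover at most $1/100$ of $Z^*$.

\emph{Counting.} Let $S$ be the size of the family of checkpoints. Call $Z^*$ \emph{productive} if $k_*$ is one of the levels considered and checkpoints from $\cP$ cover less than $1/100$ of $Z^*$. Let $S'$ be the size of the productive intervals. An unproductive $Z^*$ either has $1/100$ of its length covered by checkpoints from $\cP$, or has at most $1/100$ covered by other checkpoints. Hence
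\begin{equation}\label{checkpoints}
S \leq S' + S/100 + 101\operatorname{size}(\cP).
\end{equation}

Let $Z^*$ be productive. The next checkpoints partition it, and those of level $k > k_*$ cover at most $1/50$ of it. Let $Z$ be one of the latter. Every term of $r_{k_*} - r_k$ has $V_k = V_l$. By $(*)$, two frequencies in the same coordinate of this sum differ either by $\gg L/|Z|$ or by $O(1/(L|Z^*|))$. Therefore
\[
\norm{r_{k_*} - r_k}_Z^2 = \norm{r_{k_*} - r_k}_{Z^*}^2 + O(K^2/L) \leq 5\norm{r_{k_*}}_{Z^*}^2.
\]
Averaging over the partition of $Z^*$, the triangle inequality gives
\[
\E_Z\norm{r_{k(Z)}}_Z^2 \geq (1 - 10^{-1/2})^2\norm{r_{k_*}}_{Z^*}^2 \geq \mu/4.
\]

Now sum \eqref{energy drop} over all checkpoints, completing the partitions with intervals of the lowest level, and use \eqref{energy input}. This gives $\mu S' \ll M\mu^{-1/2} + SMK^2/L$. Together with \eqref{checkpoints}, it shows that $S \ll M\mu^{-3/2}$. The tops have size $O(S\log L)$, as required.
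\end{proof}

\section{The approximation lemma}\label{approximation sec}

We need two further standard facts. The second is the ball-growing argument of \cite{LinialSaks}.

\begin{lemma}[Fourier control]\label{fourier}
Let $I = I_j(x)$ be interior, let $Y = Y_j(x)$, and let $N^{-1} \leq \rho \leq 1$. Suppose that $\norm{F_1}_Y, \norm{F_2}_Y \ll 1$, and that $\norm{F_i}_{\mathrm{Four}(Y)} \ll \rho$ for some $i$. Then $\E_I|A_j(F_1,F_2,1)| \ll \rho^{1/2}$.
\end{lemma}

\begin{proof}
Extend the $F_i$ by zero outside $Y$, and remove the absolute value with a 1-bounded function on $I$. At a cost of $O(\rho^{1/2})$, replace $1_\cN$ by a trapezoid whose Fourier transform has $L^1$-norm $O(\rho^{-1/2})$. Each frequency of the trapezoid contributes $O(\rho)$, by Fourier inversion and Parseval's identity.
\end{proof}

\begin{lemma}[Colouring]\label{colouring}
A graph with at most $K$ vertices, where $K \geq 2$, can be partitioned into classes of diameter $O(\log K)$. The classes can be given $O(\log K)$ colours so that no edge joins distinct classes of the same colour.
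\end{lemma}

\begin{proof}
Grow a ball until its next layer would fail to double it. Make the ball a class, set the next layer aside, and continue with the vertices that remain. These classes contain at least half of the vertices and may share one colour. Repeat with a new colour on the vertices set aside.
\end{proof}

\begin{proof}[Proof of Lemma \ref{approximation}]
Put $\epsilon := \delta^{80}$ and $N_0 := 2^{1/\delta}$. Until the final step we consider only scales $j > 1/\delta$. Every parameter introduced below lies between $1/\qp(\delta)$ and $\qp(\delta)$, so $N \geq N_0$ is large enough for all our purposes. We discard certain interior intervals, of total size $O(\delta)$. On each remaining interval we approximate $A_j$ outside a subset of density $O(\delta^{73})$.

\emph{Step 1: the uniform part of $h$.} Apply Lemma \ref{weak} to $h$ on $\Omega$, with the dictionary of linear phases, with $\mu = \delta^3$, and with $\rho$ to be chosen. For $Z = Z_j(x)$ put $u_Z := (h - v_Z)1_Z$. Discard each interior $I \subset Z$ of scale $j$ with $\E_I|A_j(f_1,f_2,u_Z)| \geq \epsilon$, and let $\eta_Z$ be the proportion of $Z$ discarded. We show that these intervals have size $O(\delta)$, however many scales there are.

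Let $\rho_0 = 1/\qp(\delta)$ be the lower bound in Theorem \ref{inverse}, and put $r_i := \lceil i^C\rceil$. If $2^{-i} \leq \min(\epsilon, \eta_Z)$ and $j > Cr_i$, then that theorem gives
\begin{equation}\label{local coefficient}
\E_{Z'}\norm{u_Z}_{\mathrm{Four}(Z')} \geq \rho_0 \qquad (|Z'| = 2^{-r_i}|Z|).
\end{equation}
Choose $i_0 \leq (\log1/\delta)^{O(1)}$ such that $2^{-i_0} \leq \epsilon$ and $\sum_{i \geq i_0}2^{-i}r_i \leq \delta\rho_0^2$. Approximating $1_{Z'}$ by a trapezoid shows that $\norm{u_Z}_{\mathrm{Four}(Z')} \ll 2^{r_i}\rho^{1/3}$. We may therefore fix $\rho = 1/\qp(\delta)$, with $\rho \leq \rho_0/2$, so that \eqref{local coefficient} fails for $i = i_0$. Thus $\eta_Z < 2^{-i_0}$ for every $Z$.

Now let $i > i_0$. We have $\norm{u_Z}_{\mathrm{Four}(Z')} \leq \rho + \norm{v_Z - v_{Z'}}_{Z'}$, so \eqref{local coefficient} and Lemma \ref{weak}(ii) imply that
\[
m(Z) - \E_{Z'}m(Z') \geq \rho_0^2/4.
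\]
The average of $m$ over the intervals of a given level is bounded and monotone in the level. Hence the $Z$ satisfying this inequality have size $O(r_i\rho_0^{-2})$. Those with $j \leq Cr_i$ have size $O(r_i)$. The discarded intervals therefore have size $\ll \sum_{i > i_0}2^{-i}r_i\rho_0^{-2} \leq \delta$.

\emph{Step 2: stabilising $h$.} The polynomials $v^Z$ from Step 1 have complexity $K = \qp(\delta)$. Apply Lemma \ref{stable} to them, taking the labels to be the frequencies, with a parameter $L = \qp(\delta)$ to be fixed in Step 3. We call the resulting trees \emph{$h$-trees}. Their tops have size at most $\delta^{-9/2}(\log1/\delta)^{O(1)}$.

Fix an $h$-tree with more than one member, with top $Z^*$ and polynomial $h^*$. For $Z = Z_j(x)$ in this tree, $\norm{v_Z - h^*}_Z \ll \delta^{3/2}$. Apply Lemma \ref{improving}(i) to $\delta^{-3/2}(v_Z - h^*)1_Z$, and discard its exceptional intervals. Over all scales these have size $\ll \sum_{j > 1/\delta}2^{-cj} \ll \delta$. On each remaining interior $I$ we now have
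\begin{equation}\label{h replaced}
A_j(f_1,f_2,h) = A_j(f_1,f_2,h^*) + O(\delta)
\end{equation}
outside a subset of density $O(\delta^{79})$.

By Lemma \ref{stable}(ii), two frequencies of $h^*$ are either within $1/(L|Z^*|)$ of each other or more than $L/|Z^*|$ apart. Merge those of the first kind, which changes $h^*$ on $Z^*$ by $O(K/L)$. The coefficients $\beta_\theta$ then satisfy $\sum|\beta_\theta| \leq K$ and $\sum|\beta_\theta|^2 \ll 1$.

Put $\rho_1 := (\epsilon/K)^2$ and $L_1 := \rho_1^{-C}$. Join two frequencies if their difference lies within $1/(L|Z^*|)$ of a rational with denominator at most $L_1$, and apply Lemma \ref{colouring}. In each class $\mathfrak c$ choose a frequency $\theta_{\mathfrak c} \in \R$. Every frequency of $\mathfrak c$ lies within $O((\log K)/(L|Z^*|))$ of $\theta_{\mathfrak c} + \sigma$, for some rational $\sigma \in [0,1)$ with denominator at most $D := L_1^{O(\log K)}$. Hence on $Z^*$ we have
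\begin{equation}\label{classes}
h^*(z) = \sum_{\mathfrak c}e(\theta_{\mathfrak c}z)h_{\mathfrak c}(z) + O(K^2/L).
\end{equation}
Here $h_{\mathfrak c}$ is a trigonometric polynomial whose frequencies are these distinct rationals $\sigma$, and whose coefficients have the moduli $|\beta_\theta|$.

Let $\Psi(x)$ be the mean over $n$ of the periodic function $\sum_{\mathfrak c}|h_{\mathfrak c}(x+P(n))|^2$. Expanding the squares shows that $\E_{Z^*}\Psi \ll 1$, and that
\begin{equation}\label{Psi}
\E_{n \in \cN}\sum_{\mathfrak c}|h_{\mathfrak c}(x+P(n))|^2 = \Psi(x) + O(K^2D^2/N).
\end{equation}
Note that $\Psi$ does not depend on the scale. Remove the points $x \in Z^*$ with $\Psi(x) > \delta^{-6}$. Over all $h$-trees, the removed points have density $O(\delta)$ in $\Omega$. We ignore them from now on.

\emph{Step 3: stabilising $f_1$ and $f_2$.} We have
\[
a_2(x+a_1n)^2 - a_1(x+a_2n)^2 = (a_2-a_1)x^2 + a_1a_2(a_1-a_2)n^2.
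\]
So there are rational polynomials $Q_0, Q_1, Q_2$, each of degree exactly two, with
\[
x + P(n) = Q_0(x) + Q_1(x+a_1n) + Q_2(x+a_2n).
\]
Consequently, for every $\theta \in \R$ and all functions $F_1, F_2, F_3$,
\begin{equation}\label{modulation}
A_j\bigl(F_1, F_2, e(\theta\,\cdot)F_3\bigr) = e(\theta Q_0)\,A_j\bigl(e(\theta Q_1)F_1, e(\theta Q_2)F_2, F_3\bigr).
\end{equation}

Call $Y = Y_j(x)$ \emph{active} if $Z_j(x)$ lies in our $h$-tree. Fix a colour. Let $\theta = \theta_{\mathfrak c} + \sigma$ and $\theta' = \theta_{\mathfrak c'} + \sigma'$ come from distinct classes of this colour. By Lemma \ref{stable}(ii), the difference $\theta - \theta'$ is not within $L/(2|Z_j(x)|)$ of any rational with denominator at most $L_1$. Weyl's inequality therefore gives
\begin{equation}\label{weyl}
\norm{e((\theta-\theta')Q_i)}_{\mathrm{Four}(Y)} \ll L_1^{-c} \leq \rho_1^3 \qquad (Y \text{ active},\ i = 1,2).
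\end{equation}

On each maximal active interval, apply Lemma \ref{weak} to $(f_1,f_2)$, with parameters $\rho_1$ and $\mu_1 := \delta^{42}$. Use the dictionary consisting of
\[
y \mapsto e\bigl(\xi y - (\theta_{\mathfrak c}+\sigma)Q_i(y)\bigr)\mathbf e_i,
\]
where $\xi \in \T$, $i \in \{1,2\}$, the class $\mathfrak c$ has our colour, and $\sigma$ is a frequency of $h_{\mathfrak c}$. Denote the resulting combinations by $w_Y$ and $w^Y$.

Given a combination $w$, let $\tilde w$ be the vector whose $(i,\mathfrak c)$-coordinate is $e(\theta_{\mathfrak c}Q_i)$ times the sum of the terms of $w$ with indices $i$ and $\mathfrak c$. If $w$ has weight $O(1/\rho_1)$, then \eqref{weyl} gives
\begin{equation}\label{isometry}
\norm{\tilde w}_Y^2 = \norm{w}_Y^2 + O(\rho_1) \qquad (Y\text{ active}).
\end{equation}
Each function $e(-\sigma Q_i)$ has period $O(D)$. Expanding it into linear phases, we see that $\tilde w^Y$ is a labelled polynomial of complexity $K_1 := CD\rho_1^{-2}\mu_1^{-1}$. We give a frequency $\xi$ the label $a_1\xi$ in the coordinates $(1,\mathfrak c)$, and the label $-a_2\xi$ in the coordinates $(2,\mathfrak c)$.

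None of $K$, $L_1$, $D$, $K_1$ depends on $L$, so we may now fix $L := (K_1/\mu_1)^{10}$. Delete the inactive members of the family $\cP$ just obtained. By \eqref{isometry}, the polynomials $\tilde w^Y$ satisfy \eqref{input} with $\mu_1$ in place of $\mu$. Apply Lemma \ref{stable}, and call the resulting trees \emph{$f$-trees}. Summed over all $h$-trees and all colours, their tops have size at most
\begin{equation}\label{f tops}
\delta^{-9/2}\mu_1^{-3/2}(\log1/\delta)^{O(1)} \leq \delta^{-68}.
\end{equation}

\emph{Step 4: the error terms.} Let $Y = Y_j(x)$ be active and lie in an $f$-tree with more than one member, whose polynomial we denote by $g$. Let $I = I_j(x)$ be interior. Put $F_{i,\mathfrak c} := e(\theta_{\mathfrak c}Q_i)f_i$, and write
\[
F = g + d + u, \qquad d := \tilde w_Y - g, \qquad u := F - \tilde w_Y.
\]
By Lemma \ref{weak}(iii), Lemma \ref{stable}(i) and \eqref{isometry}, we have $\norm{d}_Y^2 \ll \mu_1$. Every coordinate of $F$, $g$, $d$ and $u$ has norm $O(1)$ on $Y$. By Lemma \ref{weak}(i) and \eqref{weyl}, for each frequency $\sigma$ of $h_{\mathfrak c}$ we have
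\begin{equation}\label{u uniform}
\norm{e(\sigma Q_i)u_{i,\mathfrak c}}_{\mathrm{Four}(Y)} \ll \rho_1.
\end{equation}

Abbreviate $A_j(F_{1,\mathfrak c}, F'_{2,\mathfrak c}, h_{\mathfrak c})$ to $\langle F,F'\rangle_{\mathfrak c}$. By \eqref{classes} and \eqref{modulation}, our colour contributes $\sum_{\mathfrak c}e(\theta_{\mathfrak c}Q_0)\langle F,F\rangle_{\mathfrak c}$ to $A_j(f_1,f_2,h^*)$. Suppressing $\mathfrak c$, bilinearity gives
\[
\langle F,F\rangle - \langle g,g\rangle = \langle d,F\rangle + \langle F,d\rangle - \langle d,d\rangle + \bigl(\langle u,F\rangle + \langle g,u\rangle - \langle u,d\rangle\bigr).
\]

For the bracketed terms, expand $h_{\mathfrak c}$ and apply \eqref{modulation}, \eqref{u uniform} and Lemma \ref{fourier}. Summed over $\mathfrak c$, their moduli have mean $O(K\rho_1^{1/2}) = O(\epsilon)$ on $I$.

The coordinates of $F$ are 1-bounded. So \eqref{Psi} and the Cauchy--Schwarz inequality give, at every point,
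\[
\sum_{\mathfrak c}\bigl(|\langle d,F\rangle_{\mathfrak c}| + |\langle F,d\rangle_{\mathfrak c}|\bigr) \ll \delta^{-3}\norm{d}_Y \ll \delta^{18}.
\]
In the same way,
\[
\Bigl(\sum_{\mathfrak c}|\langle d,d\rangle_{\mathfrak c}(x)|\Bigr)^2 \ll \delta^{-6}\,\E_{n\in\cN}|d(x+a_1n)|^2|d(x+a_2n)|^2.
\]
Since $a_1 \neq a_2$, the right-hand side has mean $O(\delta^{-6}\mu_1^2) = O(\delta^{78})$ on $I$.

By Markov's inequality, each colour therefore produces an error $O(\delta^2)$ outside a subset of $I$ of density $O(\delta^{74})$. There are fewer than $1/\delta$ colours. Suppose that $I$ has not been discarded, and that its $f$-tree of every colour has more than one member. Recalling \eqref{h replaced}, we conclude that
\begin{equation}\label{model}
A_j(x) = A_j^*(x) + O(\delta), \qquad A_j^* := \sum_{\mathfrak c}e(\theta_{\mathfrak c}Q_0)A_j(g_{1,\mathfrak c}, g_{2,\mathfrak c}, h_{\mathfrak c}),
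\end{equation}
outside a subset of $I$ of density $O(\delta^{73})$. The sum is now over classes of all colours.

\emph{Step 5: the main term is independent of the scale.} Let $j < l$. Suppose that $Z_j(x)$ and $Z_l(x)$ lie in the same $h$-tree, and that $Y_j(x)$ and $Y_l(x)$ lie in the same $f$-tree for each colour. Then $A_j^*(x)$ and $A_l^*(x)$ are the same linear combination, with coefficients of total modulus at most $KK_1^2$, of the averages
\[
\E_ne\bigl(\gamma n + \sigma P(n)\bigr)
\]
taken at the two scales. Here $\gamma = a_1\xi_1 + a_2\xi_2$ is a difference of two labels of $g$, and $\sigma$ has denominator $q \leq D$.

Split $n$ into residue classes modulo $q$. If $\gamma$ is further than $L/|Y_j(x)|$ from $q^{-1}\Z$, then the average is $O(1/L)$ at both scales. Otherwise Lemma \ref{stable}(ii) places $\gamma$ within $1/(L|Y_l(x)|)$ of $q^{-1}\Z$. The two averages then equal the same complete exponential sum, up to $O(1/L)$. Hence
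\begin{equation}\label{constant}
A_j^*(x) = A_l^*(x) + O(\delta).
\end{equation}

\emph{Step 6: the family $\cS$.} Call a scale $l$ a \emph{break} for $x$ if one of the following holds:
\begin{itemize}
\item $l \leq 1/\delta$ or $l = J$;
\item $Z_l(x)$ and $Z_{l+1}(x)$ lie in different $h$-trees;
\item $Y_l(x)$ is the top of an $f$-tree attached to the $h$-tree containing $Z_l(x)$.
\end{itemize}
Whether $l$ is a break depends only on $I_l(x)$. By Step 2 and \eqref{f tops}, the expected number of breaks is at most $\delta^{-70}$. For each break $l$, put $I_j(x)$ into $\cS$, where $j$ is the largest interior scale with $j \leq l$, if there is one. This rule depends only on $I_j(x)$, so $\cS$ has size at most $\delta^{-70}$. Parts (i) and (ii) of the lemma are clear.

Let $j$ be interior for $x$, and suppose that $l := \pi_x(j) > j$. There is no break in $[j,l)$. So the scales $j$ and $l$ belong to the same trees, each of which has more than one member, and \eqref{constant} holds. It remains to apply \eqref{model} on the intervals of $\cS \cup\cT$. These have size at most $2\delta^{-71}$, so the union of their exceptional subsets has density $O(\delta^2)$. Adding the discarded intervals and the removed points gives a set of density $O(\delta)$, which proves (iii).
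\end{proof}

\section{Other polynomial families}

We do not prove the conjecture for general triples, and we close by indicating where the argument is special. It uses twice that the relevant resonances involve only pairs of frequencies. First, \eqref{modulation} shows that a frequency of $h$ determines, up to rationals, the quadratic phases relevant to $f_1$ and $f_2$. Secondly, the quantity $\gamma$ in Step 5 is a difference of two labels, which is what allows the graph argument in Lemma \ref{stable}. With three linear terms one meets $a_1\xi_1 + a_2\xi_2 + a_3\xi_3$ instead, and we know of no substitute for $(*)$.

\begin{thebibliography}{99}

\bibitem{Bergelson} V. Bergelson, \emph{Ergodic Ramsey theory---an update}, in Ergodic theory of $\Z^d$ actions, London Math. Soc. Lecture Note Ser. 228, 1996.

\bibitem{BL} V. Bergelson and A. Leibman, \emph{A nilpotent Roth theorem}, Invent. Math. 147 (2002).

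\bibitem{BourgainArithmetic} J. Bourgain, \emph{Pointwise ergodic theorems for arithmetic sets}, Publ. Math. IH\'ES 69 (1989).

\bibitem{BourgainLambda} J. Bourgain, \emph{On $\Lambda(p)$-subsets of squares}, Israel J. Math. 67 (1989).

\bibitem{BourgainDouble} J. Bourgain, \emph{Double recurrence and almost sure convergence}, J. Reine Angew. Math. 404 (1990).

\bibitem{BGS} B. Bychawski, B. G{\l}owacki and I. Spyrydonov, \emph{Further bounds in the polynomial Szemer\'edi theorem}, arXiv:2610.12032.

\bibitem{Calderon} A. P. Calder\'on, \emph{Ergodic theory and translation-invariant operators}, Proc. Nat. Acad. Sci. USA 59 (1968).

\bibitem{DL} J.-M. Derrien and E. Lesigne, \emph{Un th\'eor\`eme ergodique polynomial ponctuel pour les endomorphismes exacts et les K-syst\`emes}, Ann. Inst. H. Poincar\'e Probab. Statist. 32 (1996).

\bibitem{Frantzikinakis} N. Frantzikinakis, \emph{Multiple ergodic averages for three polynomials and applications}, Trans. Amer. Math. Soc. 360 (2008).

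\bibitem{GT} B. Green and T. Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. 175 (2012).

\bibitem{HLY} R. Han, M. Lacey and F. Yang, \emph{Averages along the square integers: $\ell^p$-improving and sparse inequalities}, Tunis. J. Math. 3 (2021).

\bibitem{HK} B. Host and B. Kra, \emph{Convergence of polynomial ergodic averages}, Israel J. Math. 149 (2005).

\bibitem{KMPWW} D. Kosz, M. Mirek, S. Peluse, R. Wan and J. Wright, \emph{The multilinear circle method and a question of Bergelson}, arXiv:2411.09478.

\bibitem{KMT} B. Krause, M. Mirek and T. Tao, \emph{Pointwise ergodic theorems for non-conventional bilinear polynomial averages}, Ann. of Math. 195 (2022).

\bibitem{KKL} N. Kravitz, B. Kuca and J. Leng, \emph{Quantitative concatenation for polynomial box norms}, arXiv:2407.08636.

\bibitem{Kuca} B. Kuca, \emph{True complexity of polynomial progressions in finite fields}, Proc. Edinb. Math. Soc. 64 (2021).

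\bibitem{Leibman} A. Leibman, \emph{Convergence of multiple ergodic averages along polynomials of several variables}, Israel J. Math. 146 (2005).

\bibitem{LengPeriodic} J. Leng, \emph{Efficient equidistribution of periodic nilsequences and applications}, arXiv:2306.13820.

\bibitem{Leng} J. Leng, \emph{Efficient equidistribution of nilsequences}, arXiv:2312.10772.

\bibitem{LSS} J. Leng, A. Sah and M. Sawhney, \emph{Quasipolynomial bounds on the inverse theorem for the Gowers $U^{s+1}[N]$-norm}, arXiv:2402.17994.

\bibitem{LinialSaks} N. Linial and M. Saks, \emph{Low diameter graph decompositions}, Combinatorica 13 (1993).

\bibitem{OpenAI} OpenAI, \emph{Pointwise multiple ergodic averages for mixing transformations}, preprint (2026), github.com/openai/math.

\bibitem{PP} S. Peluse and S. Prendiville, \emph{A polylogarithmic bound in the nonlinear Roth theorem}, Int. Math. Res. Not. (2022).

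\bibitem{PSS} S. Peluse, A. Sah and M. Sawhney, \emph{Effective bounds for Roth's theorem with shifted square common difference}, arXiv:2309.08359.

\bibitem{Pisier} G. Pisier, \emph{Remarques sur un r\'esultat non publi\'e de B. Maurey}, S\'eminaire d'Analyse Fonctionnelle 1980--81, \'Ecole Polytechnique.

\bibitem{Tibshirani} R. Tibshirani, \emph{Regression shrinkage and selection via the lasso}, J. Roy. Statist. Soc. Ser. B 58 (1996).

\end{thebibliography}

\end{document}
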